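\documentclass[preprint,aps,12pt,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,slashed}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{An Obstruction to the Supersymmetric Kinematic Algebra\\ From the Soft Sector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The kinematic algebra of self-dual Yang-Mills theory yields numerators which are polynomial and obey the Jacobi identities off shell. We prove that these two properties cannot both be extended to $\mathcal N=4$ super-Yang-Mills theory beyond one loop. At zero momentum, gluons act on a loop as translations and gluinos act as supercharges. We derive an identity which any local colour-dual two-loop integrand imposes on the traces of these generators, and show that it fails for sixteen gluinos and one gluon. More generally, the dimensionally regulated theory has no local BCJ numerators at $L\geq2$ loops with $8L+1$ or more legs. The proof uses no ansatz, and assumes neither a bound on the powers of loop momenta nor manifest supersymmetry.
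\end{abstract}

\maketitle

\section{Introduction}

The colour factors of a gauge theory satisfy Jacobi identities because they are made of structure constants. Bern, Carrasco and Johansson (BCJ) discovered that the kinematic numerators of tree amplitudes can be arranged to satisfy the same identities~\cite{BCJ}. They conjectured that this remains possible for loop integrands, with the loop momenta off shell~\cite{BCJloop}. Whenever it is, a gravity integrand follows by squaring~\cite{BDHK}.

Monteiro and O'Connell explained the duality in the self-dual sector, where the numerators are built from the structure constants of area-preserving diffeomorphisms~\cite{MO}. They also showed that this algebra governs the MHV trees. Because the self-dual structure constants are polynomial and obey the Jacobi identity off shell, they can be used inside loops~\cite{BIMO}. Ref.~\cite{MO} asked how to go beyond the MHV sector, and what the supersymmetric version of the algebra is. At tree level both questions now have answers. The algebra was extended to the NMHV sector in~\cite{CJTW,BGJ} and to all sectors by Mansfield~\cite{Mansfield}; a homotopy version is due to Reiterer~\cite{Reiterer}. For super-Yang-Mills (SYM) theory, pure spinors provide both local tree numerators~\cite{MSS} and a kinematic algebra~\cite{BG,BJKMSW}.

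At loop level, pure Yang-Mills theory is known to be obstructed. Following Bern, Davies and Nohle~\cite{BDN}, an exhaustive search by Edison, Mangan and Pavao excluded local Lorentz-invariant numerators for four gluons at two loops, and traced the failure to a cut of bowtie shape~\cite{EMP}; see also~\cite{LY}. Sung has found an obstruction for six gluons at one loop~\cite{Sung}. The two-loop failure restricts supersymmetric actions which can be truncated to pure Yang-Mills theory~\cite{BJKMSW}. It does not restrict numerators in which the whole supermultiplet has been summed.

Indeed, $\mathcal N=4$ SYM has supplied the best evidence for the conjecture. Local numerators are known through seven points at one loop~\cite{BM,Perfecting} and through five points at two loops~\cite{MS}. The four-point integrand is known in dual form through four loops~\cite{FourLoop}. Other constructions, which do not insist on locality, reach five points at three loops and six points at two loops~\cite{CJ,CLYZ,SixPoint}. Searches at five loops have not succeeded~\cite{FiveLoop}, but they concern particular ans\"atze. To our knowledge, no obstruction has been proved for this theory.

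Here we prove one. \emph{For every $L\geq2$ and every $M\geq8L+1$, the $L$-loop $M$-point integrand of dimensionally regulated $\mathcal N=4$ SYM has no polynomial numerators which obey the Jacobi identities and reproduce the unitarity cuts.} The failure occurs in a component with $8L$ gluinos, the remaining legs being gluons, and all external states may be four dimensional. The local, off-shell algebra of~\cite{MO} therefore has no completion which generates the integrands of the maximally supersymmetric theory.

The argument takes place near zero external momentum. There, a loop with its legs symmetrised behaves as a composite gluon, and the Jacobi identities force this gluon to commute with the legs from which it is made. This ties together two contact terms which unitarity fixes separately. Supersymmetry sets both terms to zero, unless each loop carries enough gluinos to absorb its fermion zero modes. When it does, they differ by a factor of two.

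Section~\ref{sec:background} states our assumptions and collects the tools we need. In section~\ref{sec:algebra} we describe the kinematic algebra at zero momentum and compute its traces. Section~\ref{sec:twoloop} derives the identity that these traces would have to obey, and section~\ref{sec:sym} shows that they violate it. Section~\ref{sec:concl} discusses the scope of the result.

\section{Background material}
\label{sec:background}

We first say precisely what is required of the numerators. We then describe a set of Feynman numerators to compare them with, and the kinematic region in which the comparison is made.

\subsection{The BCJ relations at loop level}

An $L$-loop amplitude is written as a sum over cubic graphs,
\begin{equation}
\mathcal A_M^{(L)}\propto\sum_\Gamma\frac1{S_\Gamma}\int\prod_{i=1}^Ld^D\ell_i\;\frac{c(\Gamma)\,n(\Gamma)}{\prod_eD_e},\qquad D_e=p_e^2,
\end{equation}
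where $p_e$ is the momentum of the internal edge $e$. We use ten-dimensional notation for the $\mathcal N=4$ multiplet, so that a gluino has a sixteen-component wavefunction $\chi$. These wavefunctions are anticommuting, which removes all signs from permutations of legs.

All momenta are complex. External momenta and gluon polarisations are four dimensional, while the loop momenta have two further components, as in dimensional regularisation. Numerators valid in any dimension $6\leq D\leq10$ restrict to this setting.

We will show that the following requirements are incompatible.
\begin{itemize}
\item[(J)] The numerator is a function of the labelled graph and the momenta on its edges. It is antisymmetric at each vertex, and obeys the Jacobi identities for arbitrary loop momenta.
\item[(C)] The numerators reproduce the colour-ordered maximal and next-to-maximal cuts~\cite{MaxCuts}.
\item[(P)] The numerators are local: they are polynomial in the momenta and linear in each external wavefunction.
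\end{itemize}
External legs are always on shell. We will not apply (J) or (C) to any graph containing a tadpole or a bubble.

Suppose that legs $a$ and $b$ are adjacent on a loop. The corresponding Jacobi identity is
\begin{equation}
\label{jacobi}
n(\ldots a,b\ldots)-n(\ldots b,a\ldots)=n(\ldots[a,b]\ldots),
\end{equation}
where in the last graph the two legs merge before they reach the loop. Now cut every edge except the one between $a$ and $b$, and add the two colour orderings of these legs. The third graph cancels, so (C) fixes
\begin{equation}
\label{nmc}
\frac{n(\ldots a,b\ldots)}{D}+\frac{n(\ldots b,a\ldots)}{D'} .
\end{equation}
This is the cut that one would obtain if $a$ and $b$ had commuting colours. The two uncut denominators are related to those of the edges before and after the pair by
\begin{equation}
\label{DD}
D+D'=D_{\rm in}+D_{\rm out}-2k_a\cdot k_b .
\end{equation}

\subsection{Background fields and Feynman numerators}

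The cuts of a single loop can be computed in background Feynman gauge~\cite{Abbott}. We use the second-order form of the fermion rules~\cite{Morgan}, writing the gluino fluctuation as the background Dirac operator acting on a new field. The kinetic operator of the vector and spinor fluctuations is then $p^2-\mathcal V$. The terms in $\mathcal V$ linear in a background gluon or gluino are
\begin{equation}
\label{vertices}
V_\epsilon=\epsilon\cdot(p_{\rm in}+p_{\rm out})\,\mathbf 1+k_\mu\epsilon_\nu\Sigma^{\mu\nu},
\qquad
V_\chi=\begin{pmatrix}0&\chi\gamma_\mu\slashed p\\ \gamma^\nu\chi&0\end{pmatrix}.
\end{equation}
Here $\Sigma^{\mu\nu}$ is proportional to the spin generator, and $p$ is the momentum of the gluino line next to the vertex. A constant has been absorbed into $\chi$.

A polygon has the Feynman numerator $\Str(V_1V_2\cdots)$. The ghosts and the Jacobian of the change of variables couple only to background gluons, and we include them in $\Str$ with their usual weights. The supertrace is cyclic, and $\Str\mathbf 1=0$.

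There are also seagull vertices, which are polynomial. We need the value of only one of them. A constant gauge field with polarisation $\sigma$, whose colour commutes with the rest of the background, enters through the shift $p\to p-\sigma$. Its seagull with any other leg $b$ is therefore
\begin{equation}
\label{seagull}
V_{\sigma b}=-\,\sigma\cdot\frac{\partial V_b}{\partial p},
\end{equation}
where the derivative shifts the momentum running around the loop.

We will work with \emph{dumbbell} graphs. These consist of two loops joined by one edge, the bridge, with every external leg attached directly to a loop. The bridge momentum $K$ will always be cut. The second loop then acts on the first as one more on-shell leg, which we call $y$. To find its wavefunction, strip the wavefunction of the bridge from the second supertrace, and multiply by $\eta^{\mu\nu}$ for a bosonic bridge or by $\slashed K$ for a fermionic one.

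We denote the resulting polynomial Feynman numerator by $\tilde n(\Gamma)$. By (C), it equals $n(\Gamma)$ on the maximal cut. The combination~\eqref{nmc} equals the same combination of Feynman numerators plus a seagull term.

\subsection{Soft kinematics}
\label{sec:soft}

Fix the wavefunction of each external leg to be a helicity state. Its momentum is still free to vary in a null two-plane $T_i$. For a gluino with spinor $\lambda$, or a gluon with polarisation $\lambda\tilde\mu$, we take $k=\lambda\tilde\lambda$ with $\tilde\lambda$ arbitrary; the opposite helicities are conjugate. The kinematic space of a dumbbell is then a vector space, whose coordinates are the two loop momenta and the $k_i\in T_i$ with $\sum k_i=0$.

A \emph{soft point} is a point where all $k_i$ vanish and the loop momenta $\ell$ and $\ell'$ are null. Every $D_e$ vanishes there. We take the soft point and the wavefunctions to be generic. In particular, the four-dimensional parts $\hat\ell$ and $\hat\ell'$ are not null, and they span a non-degenerate plane.

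The three-dimensional space $\hat\ell^\perp$ contains no null two-plane, so it meets $T_i$ in a line. These lines are distinct points of the conic of null directions in $\hat\ell^\perp$. Any three of them therefore span $\hat\ell^\perp$.\footnote{No two of them are orthogonal, so cutting the loop does not force $k_i\cdot k_j=0$. This would fail for strictly four-dimensional loop momenta, for which the maximal cuts of different graphs can coincide.} We obtain the following freedom in first-order variations.
\begin{itemize}
\item[(V)] For any set of at least three legs, one may prescribe each $\ell\cdot\delta k_i$ and the vector $\sum\delta k_i$, provided these agree on the value of $\ell\cdot\sum\delta k_i$. The same holds for $\ell'$.
\end{itemize}

Consider a dumbbell with at least three external legs on each loop. Let $r_\pm$ be the null directions of the plane $\hat\ell^\perp\cap\hat\ell'^\perp$, and write
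\begin{equation}
K=\kappa_+r_++\kappa_-r_-+K_\parallel ,
\end{equation}
with $K_\parallel$ in the span of $\hat\ell$ and $\hat\ell'$. At the soft point, specifying $\delta D_e$ for all edges of the first loop amounts to specifying $\ell\cdot\delta\ell$ and the $\ell\cdot\delta k_i$ of its external legs. The second loop is similar. These data determine $\delta K_\parallel$. By (V), they and $\delta\kappa_\pm$ can all be chosen freely. Hence the $D_e$ of the loop edges, together with $\kappa_\pm$, form part of a system of local coordinates.

Take any variation for which $\delta K$ is null and $\delta\kappa_+\neq0$. Follow the straight line in these coordinates, with parameter $t$, and add a correction $tw$ to $\kappa_-$. Then
\begin{equation}
K^2/t^2=2(r_+\cdot r_-)\,\delta\kappa_+\,w+O(t).
\end{equation}
By the implicit function theorem, $K^2=0$ has a solution $w=O(t)$. We have found a curve with the given tangent, along which the bridge is cut and each loop denominator is exactly $t\,\delta D_e$. The same works with $+$ and $-$ exchanged. Two facts follow.
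\begin{itemize}
\item[(i)] The tangents of curves in the maximal cut span all variations with $\delta D_e=0$ on every loop edge. Indeed, such a variation has $\delta K_\parallel=0$, and is a linear combination of variations with $\delta K=r_+$ or $\delta K=r_-$.
\item[(ii)] For each loop edge $e$, there is a curve through the soft point on which $D_e=t$ and all other edges are cut. To obtain it, set $\delta\kappa_+=1$ and choose $\delta\kappa_-$ to make $\delta K$ null.
\end{itemize}

\section{The kinematic algebra at zero momentum}
\label{sec:algebra}

The generators of the self-dual algebra are vector fields $e^{-ik\cdot x}\epsilon\cdot\partial$, where $\epsilon$ is a positive helicity polarisation~\cite{MO}. When $k\to0$ at fixed $\epsilon$, they become translations. Equation~\eqref{vertices} shows that this is how every soft gluon acts in the full theory:
\begin{equation}
\label{softgluon}
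V_\epsilon(\ell)=2\,\epsilon\cdot\ell\;\mathbf 1 .
\end{equation}

To see how soft gluinos act, let $\chi$ be a general anticommuting spinor. The vector block of $V_\chi(\ell)^2$ is
\begin{equation}
R_{\mu\nu}(\ell)=\chi\gamma_\mu\slashed\ell\gamma_\nu\chi=\ell^\rho\,\chi\gamma_{\mu\rho\nu}\chi ,
\end{equation}
where we used $\chi\gamma_\mu\chi=0$. By cyclicity, $\Str V_\chi^{2j}=2\tr R^j$ for $j\geq1$. The matrix $R$ is antisymmetric and annihilates the null vector $\ell$. Its traces can therefore be computed on the eight transverse directions.

Choose a light-cone frame in ten dimensions with $\ell$ and $\ell'$ along the two axes. The spinor splits into $SO(8)$ spinors $S^a$ and $\tilde S^{\dot a}$ of opposite chirality, and the transverse block of $R(\ell)$ is
\begin{equation}
R_{ij}(\ell)\propto S^aS^b\,(t_at_b^T)_{ij},\qquad (t_a)_{i\dot a}=\gamma^i_{a\dot a}.
\end{equation}
The matrix $R(\ell')$ has the same form in terms of $\tilde S$. The product of the two constants of proportionality is a non-zero multiple of $\ell\cdot\ell'$.

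The Clifford relation of the $\gamma^i$ can be read as
\begin{equation}
t_at_b^T+t_bt_a^T=2\delta_{ab}\,\mathbf 1 .
\end{equation}
Thus soft gluinos act on the states in the loop as light-cone supercharges. This is the counterpart, for numerators, of the soft gravitino theorem~\cite{GP}. At zero momentum, the supersymmetric extension of the kinematic algebra is the supersymmetry algebra itself.

The $t_a$ are the off-diagonal blocks of a set of $SO(8)$ Dirac matrices. Antisymmetrised products of two, four or six of them are traceless, while the product of all eight is a block of the chirality matrix,
\begin{equation}
\label{chirality}
t_1t_2^Tt_3t_4^Tt_5t_6^Tt_7t_8^T=\pm\mathbf 1 .
\end{equation}
Hence $\Str V_\chi^j=0$ for $j<8$, and $\Str V_\chi(\ell)^8$ is a non-zero multiple of $S^1\cdots S^8$. This is the familiar zero-mode trace of the light-cone superstring and of matrix models~\cite{GSW,AIKKT}. The loop with momentum $\ell'$ absorbs the other eight components of $\chi$, so that
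\begin{equation}
\label{twotraces}
\Str V_\chi(\ell)^8\;\Str V_\chi(\ell')^8=C\,(\ell\cdot\ell')^4\,\chi^1\chi^2\cdots\chi^{16},\qquad C\neq0 .
\end{equation}
Both sides are Lorentz invariant, so this holds for all null $\ell$ and $\ell'$.

The composite leg $y$ is also simple at the soft point. A fermionic bridge gives zero, because of its factor $\slashed K$. A bosonic bridge couples to both loops through~\eqref{softgluon}. If the second loop carries the legs $i_1,\ldots,i_{m'}$, then up to a fixed non-zero normalisation
\begin{equation}
\label{Vy}
V_y(\ell)=(\ell\cdot\ell')\,\Str\big(V_{i_1}(\ell')\cdots V_{i_{m'}}(\ell')\big)\,\mathbf 1 .
\end{equation}
This covers both cases, since a supertrace with an odd number of gluinos vanishes.

The feature of $y$ that we will exploit is easiest to see for colour factors. If $z$ is an element of the colour algebra, then $y^a=\tr(T^az^{m'})$ commutes with $z$. The proof uses only the Jacobi identity, so it must have an analogue for numerators satisfying (J), contact terms included. We now work out that analogue.

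\section{Two-loop numerators}
\label{sec:twoloop}

Assume that (J), (C) and (P) hold at two loops for $m+m'+1$ legs, where $m,m'\geq3$. One leg is a gluon $s$ with polarisation $\sigma$. The others, labelled $1,\ldots,m+m'$, may be gluons or gluinos. We choose a soft point with
\begin{equation}
\label{sigmal}
\sigma\cdot\ell=0 ,
\end{equation}
and otherwise generic. This is compatible with all the conditions of section~\ref{sec:soft}: it says that the line belonging to $s$ is spanned by $\sigma$.

For a permutation $\pi$ and $0\leq j\leq m$, consider the dumbbell
\begin{equation}
\Gamma_j(\pi)=\big(s,\pi_1,\ldots,\pi_j,\,y,\,\pi_{j+1},\ldots,\pi_m\;\big|\;\pi_{m+1},\ldots,\pi_{m+m'}\big).
\end{equation}
The first list is the cyclic order on the loop with momentum $\ell$. The second is the order on the other loop, starting from the bridge. Number the edges of the first loop $0,1,\ldots,m+1$, beginning just after $s$. Thus edges $0$ and $m+1$ meet $s$, and edges $j$ and $j+1$ meet $y$.

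Condition~\eqref{sigmal} makes $V_s$ vanish at the soft point. So $\tilde n$ vanishes there, and its first variation comes entirely from varying $V_s$. Since $V_y$ is a multiple of the identity,
\begin{equation}
\label{feynmanequal}
\delta\tilde n(\Gamma_j(\pi))=\delta\tilde n(\Gamma_{j+1}(\pi))
\end{equation}
whenever the two graphs have the same momenta on their common edges.

\subsection{Contact terms}

The difference $n-\tilde n$ vanishes on the maximal cut. By fact (i), its first variation at the soft point is
\begin{equation}
\label{defa}
\delta\big(n-\tilde n\big)(\Gamma)=\sum_{e=0}^{m+1}a_e(\Gamma)\,\delta D_e+\sum_{f}a'_f(\Gamma)\,\delta D_f ,
\end{equation}
where $f$ runs over the edges of the second loop. The coefficients are unique. They record how the unknown numerators distribute the contact terms.

Let $e$ be an edge of the first loop. Exchange the two legs at its ends to obtain a graph $\Gamma'$, in which they are separated by an edge $e'$. Follow the curve of fact (ii), on which $D_e=t$. By~\eqref{DD}, $D_{e'}=-t+O(t^2)$ along this curve. The limit $t\to0$ of the cut~\eqref{nmc} then shows that $a_e(\Gamma)+a_{e'}(\Gamma')$ equals the Feynman seagull term at the soft point.

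If neither leg is $s$, that term contains the vanishing factor $V_s$. If the legs are $s$ and $b$, it is given by~\eqref{seagull}. Therefore
\begin{equation}
\label{contact}
a_e(\Gamma)+a_{e'}(\Gamma')=
\begin{cases}
0,&\text{if neither leg is }s,\\[2pt]
-\Str\big((\sigma\cdot\partial_\ell V_b)\cdots\big),&\text{if the legs are }s\text{ and }b ,
\end{cases}
\end{equation}
where the dots stand for the remaining vertices of the first loop, in order.

We now symmetrise over the numbered legs, defining
\begin{equation}
A_e^j=\sum_\pi a_e(\Gamma_j(\pi)),\qquad b_j=A^j_{j+1}\quad(0\leq j<m).
\end{equation}
Exchanging two numbered legs only reorders the sum over $\pi$. Exchanging $y$ with the numbered leg after it takes $\Gamma_j$ to $\Gamma_{j+1}$. The first line of~\eqref{contact} thus gives
\begin{equation}
\label{simple}
A^j_e=0\quad\text{if $e$ joins two numbered legs},\qquad\qquad A^{j+1}_{j+1}=-b_j .
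\end{equation}

To use the second line, introduce the symmetrised product of traces
\begin{equation}
\label{defW}
W(\ell,\ell')=\sum_\pi\Str\big(V_{\pi_1}(\ell)\cdots V_{\pi_m}(\ell)\big)\,\Str\big(V_{\pi_{m+1}}(\ell')\cdots V_{\pi_{m+m'}}(\ell')\big).
\end{equation}
In $\Gamma_0$, edge $0$ joins $s$ to $y$. Exchanging them gives $\Gamma_m$, where they are joined by edge $m+1$. Differentiating~\eqref{Vy}, we find
\begin{equation}
\label{ycorner}
A^0_0+A^m_{m+1}=-(\sigma\cdot\ell')\,W .
\end{equation}
In $\Gamma_1$, edge $0$ joins $s$ to $\pi_1$. Exchanging them gives a graph of type $\Gamma_0$, with $\pi_1$ last on the loop. By cyclicity and symmetry, differentiating one vertex of the first trace in~\eqref{defW} gives $1/m$ of the full derivative. Hence
\begin{equation}
\label{zcorner}
A^1_0+A^0_{m+1}=-\frac1m\,(\ell\cdot\ell')\;\sigma\cdot\partial_\ell W .
\end{equation}
We have not yet used the Jacobi identities. They will force the left-hand sides of these two equations to agree.

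\subsection{The Jacobi identities}

Fix $j<m$, and let $B=\{\pi_{j+1},\pi_{m+1},\ldots,\pi_{m+m'}\}$. By~\eqref{jacobi}, the difference of the numerators of $\Gamma_j(\pi)$ and $\Gamma_{j+1}(\pi)$ is the numerator of a graph with $\pi_{j+1}$ attached to the bridge. A second Jacobi identity moves this leg onto the other loop, on either side of the bridge:
\begin{align}
\label{slide}
&n(\Gamma_j(\pi))-n(\Gamma_{j+1}(\pi))\nonumber\\
&\qquad=\pm\Big[n\big(\Delta(\pi_{j+1},\pi_{m+1},\ldots,\pi_{m+m'})\big)-n\big(\Delta(\pi_{m+1},\ldots,\pi_{m+m'},\pi_{j+1})\big)\Big].
\end{align}
Here $\Delta$ is the dumbbell whose second loop carries all of $B$ in the order shown. The overall sign depends only on the orientation conventions.

Sum~\eqref{slide} over the permutations of $B$, keeping the other legs in place. Each graph $\Delta$ occurs twice, with opposite signs. The two occurrences have the same external momenta and the same momenta on the first loop. They differ only by a shift of the second loop momentum, linear in the $k_i$ with $i\in B$.

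To dispose of this shift, restrict to variations with
\begin{equation}
\label{restrict}
\delta\ell'=0,\qquad \ell'\cdot\delta k_i=0\quad\text{for all }i\in B .
\end{equation}
The shift is then tangent to the cone $\ell'^2=0$. On the other hand, (C) gives $n(\Delta)=\tilde n(\Delta)=0$ at every soft point obeying~\eqref{sigmal}, for all nearby null $\ell'$. The derivative of $n(\Delta)$ along the cone is therefore zero. It follows that the sum of~\eqref{slide} has vanishing first variation. Together with~\eqref{feynmanequal}, this gives
\begin{equation}
\label{commute}
\sum_{\text{perms of }B}\Big[\delta(n-\tilde n)(\Gamma_j(\pi))-\delta(n-\tilde n)(\Gamma_{j+1}(\pi))\Big]=0 .
\end{equation}

Now insert~\eqref{defa}. The edges of the second loop drop out because of~\eqref{restrict}. The edges $e\neq j+1$ of the first loop carry the same momentum in every term. The edge $j+1$ differs between the two graphs, but its two coefficients are opposite by~\eqref{contact}. Using~\eqref{DD}, its contribution to the bracket is
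\begin{equation}
a_{j+1}(\Gamma_j(\pi))\,(\delta D+\delta D')=a_{j+1}(\Gamma_j(\pi))\,(\delta D_j+\delta D_{j+2}).
\end{equation}

The variations $\delta D_e$ with $e\neq j+1$ remain independent under~\eqref{restrict}. To see this, note that each leg of $B$ can still move along the line $T_i\cap\hat\ell'^\perp$, which is generically not orthogonal to $\ell$. So $\ell\cdot\sum_B\delta k_i$ can take any value. Property (V) then applies to the $m$ legs outside $B$, and $\ell\cdot\delta\ell$ is free.

The coefficient of each of these $\delta D_e$ in~\eqref{commute} must therefore vanish. Summing over the arrangements of the remaining numbered legs, we obtain
\begin{equation}
\label{transport}
A_e^{j+1}-A_e^j=(\delta_{e,j}+\delta_{e,j+2})\,b_j,\qquad e\neq j+1 .
\end{equation}

Set $e=j$ with $1\leq j<m$. Equation~\eqref{simple} gives $A^{j+1}_j=0$ and $A^j_j=-b_{j-1}$, so $b_j=b_{j-1}$. All the $b_j$ thus have a common value $b$. Next set $e=j=0$. Finally, set $e=m+1$ and sum over $j$. The results are
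\begin{equation}
A^1_0-A^0_0=b,\qquad A^m_{m+1}-A^0_{m+1}=b .
\end{equation}
Hence the left-hand sides of~\eqref{ycorner} and~\eqref{zcorner} are equal, and
\begin{equation}
\label{identity}
m\,(\sigma\cdot\ell')\,W(\ell,\ell')=(\ell\cdot\ell')\;\sigma\cdot\partial_\ell W(\ell,\ell') .
\end{equation}

The unknown numerators have disappeared. Equation~\eqref{identity} is a condition on the traces of the zero-momentum algebra, and it is necessary for local BCJ numerators to exist. We derived it for generic data. Being polynomial, it must then hold for all helicity wavefunctions and all null $\ell,\ell'$ with $\sigma\cdot\ell=0$.

The same derivation applies to pure Yang-Mills theory, which offers a check. If all the numbered legs have polarisation $\epsilon$, then $W\propto(\Str\mathbf 1)^2(\epsilon\cdot\ell)^m(\epsilon\cdot\ell')^{m'}$, with $\Str\mathbf 1\neq0$. The identity would require $(\sigma\cdot\ell')(\epsilon\cdot\ell)=(\ell\cdot\ell')(\sigma\cdot\epsilon)$, which is false. This is in line with the two-loop failure found in~\cite{BDN,EMP}.

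\section{Super-Yang-Mills theory}
\label{sec:sym}

In $\mathcal N=4$ SYM, a symmetrised trace at the soft point vanishes unless it contains at least eight gluinos. So $W=0$ for every amplitude with fewer than sixteen gluinos, and~\eqref{identity} is empty. This is why it does not conflict with any known numerators. We now turn to the first amplitude for which it has content.

\subsection{The seventeen-point amplitude}

Take $m=m'=8$, and let the numbered legs be gluinos, eight of each helicity. Write their wavefunctions as $\chi_i=\zeta_i\hat\chi_i$, with $\zeta_i$ anticommuting numbers and $\hat\chi_i$ commuting spinors. Each $\hat\chi_i$ is the product of a two-component spinor and an $SU(4)$ flavour vector. For generic choices, the sixteen spinors form a basis.

Set $\chi=\sum_i\chi_i$ in~\eqref{twotraces}. Since $\zeta_i^2=0$, the left-hand side becomes exactly the sum over permutations in~\eqref{defW}. Thus
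\begin{equation}
\label{W16}
W=C\,(\ell\cdot\ell')^4\,\det(\hat\chi_1,\ldots,\hat\chi_{16})\;\zeta_1\cdots\zeta_{16}\neq0 .
\end{equation}
This formula holds for null $\ell$. We may differentiate it along $\sigma$, because~\eqref{sigmal} makes $\sigma$ tangent to the null cone. The identity~\eqref{identity} becomes
\begin{equation}
\label{contradiction}
8\,(\sigma\cdot\ell')\,W=4\,(\sigma\cdot\ell')\,W .
\end{equation}
At a generic soft point $\sigma\cdot\ell'\neq0$, and we have a contradiction. The two-loop amplitude of sixteen gluinos and one gluon has no numerators satisfying (J), (C) and (P).

The factor of two has a simple origin. The identity would hold if each numbered leg on the first loop supplied one power of $\ell\cdot\ell'$. A supercharge is the square root of a translation, and supplies half a power.

For the same reason, $\mathcal N=2$ SYM fails at nine points. Describe it as SYM in six dimensions, and take $m=m'=4$. There are now four transverse directions. The four matrices $t_a$ act as multiplication by the quaternion units, so $t_1t_2^Tt_3t_4^T=\pm\mathbf 1$ replaces~\eqref{chirality}. For eight independent gluinos, $W$ is a non-zero multiple of $(\ell\cdot\ell')^2$, and~\eqref{identity} would require $4=2$.

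\subsection{Higher-point and higher-loop amplitudes}

Return to $\mathcal N=4$ SYM, and add $r$ gluons to the numbered legs, taking $m=8$ and $m'=8+r$. In~\eqref{identity}, set all their polarisations equal to $\sigma$. A term of $W$ with one of these gluons on the first loop contains a factor $\sigma\cdot\ell$. This factor vanishes, and so does its derivative along $\sigma$, since $\sigma^2=0$. The remaining terms give~\eqref{W16} times a positive multiple of $(\sigma\cdot\ell')^r$. The contradiction~\eqref{contradiction} is unchanged. This proves our claim at two loops for all $M\geq17$.

For $L\geq3$, start again from the sixteen numbered gluinos. Replace the external gluon $s$ by a bridge leading to a chain of $L-2$ further loops, with null momenta $\ell_3,\ldots,\ell_L$ at the soft point. Consecutive loops are joined by bridges. Each new loop carries eight gluinos, and the last one also carries $M-8L\geq1$ gluons.

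The legs of the chain are kept in a fixed order throughout. We choose their wavefunctions and their order so that the gluino supertrace on each new loop is non-zero. This is possible because the symmetrised trace is non-zero. By~\eqref{softgluon}, the chain then acts on the first loop as a soft gluon whose polarisation $\sigma$ is a non-zero multiple of $\ell_3$. We impose $\ell\cdot\ell_3=0$, which is~\eqref{sigmal}, and leave the soft point otherwise generic.

Let us check that section~\ref{sec:soft} still applies. Each bridge needs the four-dimensional parts of its two loop momenta to span a non-degenerate plane. Only the pair $\ell,\ell_3$ is special. Since $\ell^2=\ell_3^2=\ell\cdot\ell_3=0$, the Gram determinant of their four-dimensional parts equals that of their two extra components, which is generically non-zero. By (V), the loop denominators and the $\kappa_\pm$ of all the bridges are again independent coordinates. The equations $K^2=0$ can be solved together, because at $t=0$ each involves only its own correction $w$. So facts (i) and (ii) hold.

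The argument of section~\ref{sec:twoloop} needs one addition: in~\eqref{restrict}, we also require $\delta D_e=0$ on the new loops. The momentum entering through $s$ can still vary throughout $\hat\ell_3^\perp$, so its product with $\ell$ is free. Property (V) applies to the seven gluinos of the first loop outside $B$. The variations used to derive~\eqref{transport} are therefore still independent. We arrive once more at~\eqref{contradiction}, now with $\sigma\cdot\ell'\propto\ell_3\cdot\ell'\neq0$. This completes the proof for all $L\geq2$ and $M\geq8L+1$.

\section{Conclusions}
\label{sec:concl}

In the self-dual sector, the kinematic algebra makes locality and the off-shell Jacobi identities manifest together. We have shown that in $\mathcal N=4$ SYM they are incompatible at every loop order beyond the first. The obstruction is the trace identity~\eqref{identity}, which the supersymmetry algebra violates once the fermion zero modes of two loops are saturated.

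Nothing was assumed about how the numerators are produced. The result therefore excludes all cubic Feynman rules based on a kinematic Lie superalgebra, with any auxiliary fields, whose loop numerators are polynomial and have the correct cuts. It also shows that no regularisation of the pure spinor rules~\cite{BG,BJKMSW} can preserve (J), (C) and (P) at once. Moreover, we used only first derivatives near one generic soft point, so (P) can be weakened to analyticity at that point. Extra denominators which depend on the loop momenta and are non-zero there, such as light-cone denominators on loop edges, cannot remove the obstruction.

The result has definite limits. It does not exclude numerators which are singular when external momenta vanish; poles in external kinematics have proved useful elsewhere~\cite{CJ,MogullOC}. It shows that such singularities are necessary if the BCJ conjecture is to hold for this theory. It does not address integrands defined only for four-dimensional loop momenta, and it leaves intact the double copy performed cut by cut~\cite{BDN,FiveLoop}.

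Nor does it settle the four-point problem at five loops. One might hope to reach four points by making the soft gluinos internal. However, an internal gluino carries a factor $\slashed K$, which vanishes at the soft point. Whether a related obstruction affects amplitudes with only external gluons remains open.

\end{document}
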